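\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title{Weak $\eps$-Nets on Convex Surfaces in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every small $\eps$ we construct a finite set in convex position in $\R^3$ whose weak $\eps$-nets for convex sets all have at least $c\,\eps^{-3/2}$ points. Thus weak nets of near-linear size do not exist in general in any dimension $d\ge3$. For the uniform measure on the sphere in $\R^d$, $d\ge4$, we lower the known upper bound to $O(\eps^{-1}\log^2(1/\eps)/\log\log(1/\eps))$. We also show that the remaining gap for the sphere is, up to a factor $\log\log(1/\eps)$, the gap in Danzer's problem in dimension $d-2$.
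\end{abstract}
\maketitle

\section{Introduction}

Given a probability measure $\mu$ on $\R^d$, a set $N\subset\R^d$ is a \emph{weak $\eps$-net} for $\mu$ if it meets $\conv A$ for every measurable set $A$ with $\mu(A)\ge\eps$. A weak $\eps$-net for a finite set $P$ is one for the uniform measure on $P$. Its points need not belong to $P$. Let $f_d(\eps)$ be the least number such that every finite set in $\R^d$ has a weak $\eps$-net of at most that size. Alon, B\'ar\'any, F\"uredi and Kleitman \cite{ABFK} proved that $f_d(\eps)$ is finite, a fact that is central to the proof of the $(p,q)$-theorem \cite{AK}. Its order of growth is a long-standing problem; see \cite[Chapter 10]{Mat} and \cite{BMN}. The basic question is whether $f_d(\eps)$ is nearly linear in $1/\eps$, as it is for families of bounded VC-dimension \cite{HW}.

We first review the published bounds known to us. Throughout, $L=\log(1/\eps)$.

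Chazelle, Edelsbrunner, Grigni, Guibas, Sharir and Welzl \cite{CEG} proved $f_d(\eps)\le\eps^{-d}L^{O(1)}$. Rubin \cite{R1,R2} obtained $f_2(\eps)=O(\eps^{-3/2-\gamma})$ for every $\gamma>0$, $f_3(\eps)=O(\eps^{-2.558})$, and $f_d(\eps)=o(\eps^{-d+1/2})$ for $d\ge4$. In the other direction, Bukh, Matou\v sek and Nivasch \cite{BMN} proved $f_d(\eps)\ge c\,\eps^{-1}L^{d-1}$.

Near-linear upper bounds are known on some convex surfaces. For planar sets in convex position, Alon, Kaplan, Nivasch, Sharir and Smorodinsky \cite{AKNSS} obtained $O(\eps^{-1}\alpha(1/\eps))$, where $\alpha$ is the inverse Ackermann function. Let $w_d(\eps)$ be the least size of a weak $\eps$-net for the uniform measure on the unit sphere in $\R^d$. Then $w_2(\eps)=O(1/\eps)$ by \cite{CEG}, and Bradford and Capoyleas \cite{BC} proved $w_d(\eps)=O(\eps^{-1}L^2)$.

Our main result answers the basic question negatively in every dimension $d\ge3$, even for points in convex position.

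\begin{theorem}\label{thm1}
For every $0<\eps\le1/4$ there is a finite set $P\subset\Z^3$ in convex position, with coordinates of size $O(\eps^{-5/2})$, such that every weak $\eps$-net for $P$ has at least $\eps^{-3/2}/192$ points. Consequently,
\[
f_d(\eps)\ge\frac1{192}\,\eps^{-3/2}\qquad\text{for all }d\ge3.
\]
\end{theorem}

The construction starts from Elekes's extremal configuration of points and lines \cite{El}. A quadratic map bends each line into a parabola. The map is chosen so that no point outside $P$ lies in more than three of the resulting convex polygons. Points of $P$ lie in many polygons, but only as vertices, so they can be avoided by deleting them.

Vertex deletion also gives lower bounds for the sphere, where we can improve the upper bound as well. From here on, $c$ and $C$ denote positive constants that depend only on $d$ and may change from line to line.

\begin{theorem}\label{thm2}
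For $d\ge4$ and all sufficiently small $\eps$,
\[
c\,\frac L\eps\le w_d(\eps)\le C\,\frac{L^2}{\eps\log L}.
\]
\end{theorem}

To describe the gap in Theorem~\ref{thm2} we need one more definition. For $0<\delta\le1$, let $D_m(\delta)$ be the least size of a set that meets every convex subset of $(0,1)^m$ of volume at least $\delta$. Put $\rho_m(\delta)=\delta D_m(\delta)$. The $\eps$-net theorem \cite{HW}, applied to inscribed ellipsoids, gives $\rho_m(\delta)=O(\log(2/\delta))$. The Danzer--Rogers problem asks whether $\rho_m$ is bounded. Solomon and Weiss \cite{SW} showed that this is equivalent to Danzer's problem: is there a set of bounded density in $\R^m$ that meets every convex body of volume one?

\begin{theorem}\label{thm3}
For $d\ge4$ and all sufficiently small $\eps$,
\[
\frac{c}{\log L}\cdot\frac L\eps\,\rho_{d-2}(\eps^{1/2})\le w_d(\eps)\le C\,\frac L\eps\,\rho_{d-2}(\eps^2).
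\]
\end{theorem}

\begin{remark}
A positive answer to Danzer's problem in $\R^{d-2}$ would make the lower bound in Theorem~\ref{thm2} sharp. Conversely, $w_d(\eps)=o(L^2/(\eps\log L))$ would imply $\rho_{d-2}(\delta)=o(\log(1/\delta))$. We do not determine the exact order of $w_d$ or of $f_3$, and Theorem~\ref{thm1} says nothing about the plane.
\end{remark}

\section{Proofs}

The first two subsections prove Theorem~\ref{thm1} and are independent of the rest. We write $[k]=\{1,\dots,k\}$. The symbol $\#$ denotes cardinality, and $|\cdot|$ denotes Lebesgue measure or Euclidean length.

\subsection{Bending the Lines}
Fix an integer $k\ge1$, put $M=5k^3$, and define the injective map
\[
\Phi(x,y)=(x,\ My+x^2,\ x^2+y^2).
\]
Let $P=\Phi([k]\times[2k^2])$, so that $\#P=2k^3$. For $(a,b)\in[k]\times[k^2]$ let
\[
P_{a,b}=\{\Phi(x,ax+b):x\in[k]\}.
\]
These are $k^3$ subsets of $P$ with $k$ points each. A point of $P$ belongs to at most $k$ of them, since $a$ determines $b$.

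\begin{lemma}[Convex Position]\label{vertex}
Every point of $P$ is a vertex of $\conv P$.
\end{lemma}

\begin{proof}
For $(x_0,y_0)\in[k]\times[2k^2]$, consider the affine function
\[
\ell(z)=z_3-2x_0z_1+x_0^2+y_0^2-\frac{2y_0}{M}\,(z_2-2x_0z_1+x_0^2).
\]
Substitution gives
\[
\ell(\Phi(x,y))=\Bigl(1-\frac{2y_0}M\Bigr)(x-x_0)^2+(y-y_0)^2 .
\]
Since $2y_0\le4k^2<M$, this vanishes at $(x_0,y_0)$ and is positive elsewhere.
\end{proof}

\begin{lemma}[Three Polygons]\label{three}
A point $z\in\R^3\setminus P$ lies in $\conv P_{a,b}$ for at most three pairs $(a,b)$.
\end{lemma}

\begin{proof}
Suppose that $z\in\conv P_{a_i,b_i}$ for four distinct pairs, $1\le i\le4$. Write $z=\E\,\Phi(X_i,a_iX_i+b_i)$, where $X_i$ is a random variable with values in $[k]$. Each $X_i$ has mean $s=z_1$. Its variance $v_i$ is at most $k^2$, and $v_i>0$ because $z\notin P$. Put $\eta=(z_2-s^2)/M$ and $\zeta=z_3-s^2$. The last two coordinates of $z$ give
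\begin{align}
a_is+b_i&=\eta-v_i/M,\label{second}\\
(a_is+b_i)^2+(1+a_i^2)v_i&=\zeta.\label{third}
\end{align}

The slopes $a_i$ are distinct. Indeed, if $a_i=a_j$, then \eqref{second} gives $|b_i-b_j|\le k^2/M<1$, and so $b_i=b_j$.

For any three indices, \eqref{second} and column operations give
\[
\det\begin{pmatrix}1&a_i&b_i\\1&a_j&b_j\\1&a_l&b_l\end{pmatrix}
=-\frac1M\det\begin{pmatrix}1&a_i&v_i\\1&a_j&v_j\\1&a_l&v_l\end{pmatrix}.
\]
The left side is an integer, and the right side has absolute value at most $3k^3/M<1$. Both therefore vanish, so the four points $(a_i,b_i)$ are collinear. As the $a_i$ are distinct, there are real numbers $\beta,\sigma$ with $a_is+b_i=\beta+\sigma a_i$ for all $i$. By \eqref{second},
\[
v_i=M(\eta-\beta-\sigma a_i).
\]
By \eqref{third}, the four numbers $a_i$ are roots of
\[
g(a)=(\beta+\sigma a)^2+M(1+a^2)(\eta-\beta-\sigma a)-\zeta .
\]
If $\sigma\ne0$, then $g$ has degree exactly three. If $\sigma=0$, then $g$ has degree exactly two, with leading coefficient $M(\eta-\beta)=v_1>0$. In neither case can $g$ have four distinct roots.
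\end{proof}

\subsection{Lower Bound in Three Dimensions: Theorem~\ref{thm1}}
Take $k=\lfloor(4\eps)^{-1/2}\rfloor$. Then $k\ge\frac14\eps^{-1/2}$ and $\eps\,\#P\le k/2$. The coordinates of $P$ are positive integers not exceeding $11k^5$, and $P$ is in convex position by Lemma~\ref{vertex}.

Let $N$ be a weak $\eps$-net for $P$. Call a pair $(a,b)$ \emph{crowded} if more than $k/2$ points of $P_{a,b}$ belong to $N$. Each point of $P$ lies in at most $k$ of the sets $P_{a,b}$, so at most $2\,\#(N\cap P)$ pairs are crowded.

If $(a,b)$ is not crowded, then $A=P_{a,b}\setminus N$ has at least $k/2\ge\eps\,\#P$ points. Hence $\conv A$ contains a point $z\in N$. Lemma~\ref{vertex} gives $P\cap\conv A=A$, and $A$ is disjoint from $N$, so $z\notin P$. By Lemma~\ref{three}, at most $3\,\#(N\setminus P)$ pairs are not crowded. Therefore
\[
k^3\le2\,\#(N\cap P)+3\,\#(N\setminus P)\le3\,\#N,
\]
and $\#N\ge k^3/3\ge\eps^{-3/2}/192$. For $d>3$, place $P$ in a three-dimensional subspace. \qed

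\subsection{Scaling}
From now on $d\ge4$, $n=d-1$, and $\eps$ is small in terms of $d$. In this subsection we pass from the sphere to the paraboloid, on which all scales are affinely equivalent. This is a form of the hyperbolic point of view of \cite{CEG,BC}.

For $x\in\R^n$ put $\hat x=(x,|x|^2)$, and let $\hat A=\{\hat x:x\in A\}$. The \emph{height} of $z=(z',z_d)\in\R^n\times\R$ is $h(z)=z_d-|z'|^2$. If $z=\E\hat X$ for a random vector $X$, then
\begin{equation}\label{variance}
h(z)=\E|X-z'|^2.
\end{equation}
The map $x\mapsto(x-x_0)/r$ lifts to an affine map of $\R^d$ that preserves the paraboloid, divides heights by $r^2$, and divides volumes by $r^{n+2}$. We call it the \emph{rescaling at $(x_0,r)$}.

Let $W(\eps)$ be the least size of a set that meets $\conv\hat A$ for every measurable $A\subset[0,1]^n$ with $|A|\ge\eps$.

\begin{lemma}[Scaling]\label{scaling}
We have $W(C\eps)\le w_d(\eps)\le2W(c\eps)$. Also,
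\begin{equation}\label{mono}
\rho_m(\delta')\ge2^{-m}\rho_m(\delta)\qquad\text{for }0<\delta'\le\delta\le1.
\end{equation}
\end{lemma}

\begin{proof}
The projective map $z\mapsto(2z',z_d-1)/(z_d+1)$ is a bijection from $\{z_d>-1\}$ onto $\{z_d<1\}$. It preserves convex hulls and takes the paraboloid onto the sphere minus its north pole. The spherical measure pulls back to a density that is bounded above and below on $[-1,1]^n$. This gives the first inequality.

For the second, note that the lift of $[-1,1]^n$ is mapped onto a set containing the lower hemisphere. Any set of measure $\eps$ has measure at least $\eps/2$ in one of the two hemispheres. It remains to rescale $[-1,1]^n$ to the unit cube.

For \eqref{mono}, take $q=\lfloor(\delta/\delta')^{1/m}\rfloor$ and cut $(0,1)^m$ into $q^m$ open cubes. This gives $D_m(\delta')\ge q^mD_m(\delta)$, and $q^m\ge2^{-m}\delta/\delta'$.
\end{proof}

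\subsection{Localizing and Boxing}
We now find a bounded convex body inside each hull, and approximate it from a small family.

\begin{lemma}[Localizing]\label{local}
There is $R=R(d)$ with the following property. Let $A\subset[0,1]^n$ satisfy $|A|\ge\eps$. Then there are an integer power of two $r\in[c\eps^{1/n},C]$ and a point $x_0\in r\Z^n\cap[0,1]^n$ such that, after rescaling at $(x_0,r)$, the set $\conv\hat A$ contains a convex body $K\subset\{|z|<R\}$ for which, with $\theta=\eps r^{-n}$,
\begin{enumerate}
\item[(i)] $K$ contains a triangle of area at least $c$;
\item[(ii)] $|K\cap\{h\le t\}|\ge c\,t\theta$ for all $0<t\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace $A$ by a compact subset of measure at least $\eps/2$. Let $B$ be a closed ball of least radius $r_0$ such that $E=A\cap B$ has measure at least $|A|/3$. Then $c\eps^{1/n}\le r_0\le\sqrt n$. By minimality there are $x_1,x_2\in E$ with $|x_1-x_2|\ge r_0$. The balls of radius $r_0/2$ about these points each contain less than a third of $A$, so some $x_3\in A$ lies outside both.

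Choose a power of two $r\in[r_0,2r_0)$. Obtain $x_0$ by rounding the coordinates of $x_1$ down to multiples of $r$, and rescale. Now $E\subset\{|x|\le\sqrt n+2\}$ and $|E|\ge\theta/6$, and the three points $x_i$ are at mutual distance at least $1/4$. Put
\[
p=\hat x_1+\frac{\hat x_3-\hat x_1}{1+|x_3|^2},\qquad K=\conv(\hat E\cup\{p\}).
\]
Then $K\subset\conv\hat A$, and $K$ is bounded in terms of $d$. The points $\hat x_1,\hat x_2,p$ are not collinear. They are also not collinear in the limit $|x_3|\to\infty$, where $p$ tends to $\hat x_1+(0,\dots,0,1)$. Compactness gives (i).

For (ii), let $o=(\hat x_1+\hat x_2)/2$, so that $h(o)=|x_1-x_2|^2/4\ge c$. Consider the map
\[
(x,\lambda)\mapsto(1-\lambda)\hat x+\lambda o,\qquad (x,\lambda)\in E\times[0,1/2].
\]
It takes values in $K$. It is injective, because a ray from $o$ meets the paraboloid at most once. Its Jacobian is $(1-\lambda)^n(h(o)+|x-o'|^2)\ge c$. The image point has height $\lambda h(o)+\lambda(1-\lambda)|x-o'|^2\le C\lambda$. Restricting to $\lambda\le t/C$, with $C\ge2$, proves (ii).
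\end{proof}

\begin{lemma}[Boxing]\label{box}
Fix $m\le d$ and constants $R,c_0>0$. For small $\eps$ there is a family of at most $e^{CL}$ parallelepipeds in $\R^m$ with the following property. For every convex $K\subset\{|z|\le R\}$ with $|K|\ge c_0\eps$, the family has members $\Pi^-\subset K\subset\Pi^+$ with $|\Pi^-|\ge c|K|$ and $|\Pi^+|\le C|K|$.
\end{lemma}

\begin{proof}
Every convex body $K\subset\R^m$ lies in a rectangular box of volume at most $m!\,|K|$; see \cite[Lemma 2.1]{GW}. By John's ellipsoid theorem, its interior contains a rectangular box of volume at least $c|K|$. We may assume that all sides of both boxes are at most $2R$. They are then at least a constant multiple of $\eps$.

Double the outer box and halve the inner one about their centers. Write each as $u+U[0,1]^m$, and round the entries of the vector $u$ and the matrix $U$ to multiples of $\eps^2$. In coordinates in which the box is a unit cube, this is a perturbation of size $O(\eps)$. The inclusions and volume bounds therefore persist. There are at most $\eps^{-C}$ possible results.
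\end{proof}

\subsection{Upper Bound for the Sphere: Theorem~\ref{thm2}}
We use dense random samples at only a few scales and sparse samples at the others. Put $T=L^{1/(4d)}$ and $q=\lceil C_1T^3\rceil$, where $C_1$ is a large constant.

Given $A$, take $x_0,r,K$ from Lemma~\ref{local}. By (ii), $|K|\ge c\theta\ge c\eps$, so Lemma~\ref{box} provides $\Pi^+\supset K$. Cut $\Pi^+$ into $q^d$ congruent cells, and let $G$ be the union of the cells contained in $K$. In coordinates in which $\Pi^+$ is a unit cube, $\partial K$ has area at most $2d$, and $K\setminus G$ lies within distance $\sqrt d/q$ of $\partial K$. Hence
\begin{equation}\label{loss}
|K\setminus G|\le \frac{C|K|}{C_1T^3}.
\end{equation}
Since $q^d=O(L)$, there are at most $e^{CL}$ possibilities for $(x_0,r,G)$.

For $\tau>0$, the layer $\Lambda(\tau)=\{z:z'\in[0,1]^n,\ 0\le h(z)\le\tau\}$ has volume $\tau$. Let $G^*\subset\conv\hat A$ be the set $G$ in the original coordinates.

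Suppose first that $|K|\ge T\theta$. Then $|G|\ge T\theta/2$ by \eqref{loss}, and $G^*\subset\Lambda(Rr^2)$. The fraction of this layer occupied by $G^*$ is at least
\[
\frac{T\theta r^{n+2}}{2Rr^2}\ge cT\eps .
\]

Suppose next that $|K|<T\theta$. Choose $\tau=T^{-2i}$, $i\in\Z$, so that $t=\tau/r^2$ lies in $(T^{-2},1]$. By \eqref{loss}, $|K\setminus G|\le Ct\theta/C_1$. If $C_1$ is large enough, Lemma~\ref{local}(ii) gives $|G\cap\{h\le t\}|\ge ct\theta$. The fraction of $\Lambda(\tau)$ occupied by $G^*$ is then at least
\[
ct\theta r^{n+2}/\tau=c\eps .
\]

There are $O(L)$ layers of the first kind and $O(L/\log T)$ of the second. Choose $\lceil C_2L/(T\eps)\rceil$ independent uniform points from each layer of the first kind, and $\lceil C_2L/\eps\rceil$ from each layer of the second. Each set $G^*$ that arises is missed with probability at most $e^{-cC_2L}$. For large $C_2$, some choice therefore meets all of them. Thus
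\[
W(\eps)\le\frac{CL^2}{\eps}\Bigl(\frac1T+\frac1{\log T}\Bigr)\le\frac{CL^2}{\eps\log L}.
\]
Lemma~\ref{scaling} transfers this bound to $w_d$. \qed

\subsection{Upper Bound from Danzer--Rogers Sets: Theorem~\ref{thm3}}
Let $K$ be as in Lemma~\ref{local}. By (i), its projection $Q$ onto some coordinate $2$-plane has area at least $c$. Since $Q$ is convex and of bounded diameter, it contains a disc of radius $c$. By (ii) and Fubini's theorem, the fiber of $K$ over some $q_0\in Q$ has $(d-2)$-dimensional volume at least $c\theta$.

By convexity, the fiber over every point of $(q_0+Q)/2$ contains a copy of that fiber scaled by $1/2$. The set $(q_0+Q)/2$ contains a point of a fixed grid of mesh $c$. Consequently there is a list of $O(1)$ cubes of dimension $d-2$ and side $2R$, independent of $K$, one of which meets $K$ in volume at least $c\theta$. It follows that $C\,D_{d-2}(c\theta)$ points meet every such $K$.

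For each $r$ there are at most $Cr^{-n}$ choices of $x_0$. Summing over the $O(L)$ values of $r$ and using \eqref{mono}, we get
\[
W(\eps)\le C\sum_r r^{-n}D_{d-2}(c\eps r^{-n})\le C\,\frac L\eps\,\rho_{d-2}(c\eps).
\]
Lemma~\ref{scaling} now gives the upper bound in Theorem~\ref{thm3}. \qed

\subsection{Lower Bounds for the Sphere: Theorems~\ref{thm2} and~\ref{thm3}}
Let $N$ be a set that attains $W(\eps)$. Put $m=d-2$, and write $z'=(u(z),y(z))\in\R\times\R^m$. We use the scales $r=2^{-j}$ with $\eps^{1/(3n)}\le r\le1$, of which there are at least $cL$. Define
\[
\omega_r(z)=\begin{cases}\sqrt{h(z)}/r&\text{if }0\le h(z)\le nr^2,\\0&\text{otherwise.}\end{cases}
\]
For fixed $z$, the nonzero values of $\omega_r(z)$ form a geometric progression bounded by $\sqrt n$. Hence, for any fixed constant $C_3$,
\begin{equation}\label{sums}
\sum_r\omega_r(z)\le C,\qquad\sum_r\min\{1,C_3L\,\omega_r(z)\}\le C\log L .
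\end{equation}

Fix $r$ and an open dyadic cube $I\subset[0,1]^n$ of side $r$. Let $N_I=\{z\in N:z'\in I\}$ and $\delta=2\eps r^{-n}\le2\eps^{2/3}$. Rescale $I$ to $(0,1)^n$, with each point keeping its weight $\omega=\omega_r$. We claim that every open convex $B\subset(0,1)^m$ with $|B|\ge\delta$ satisfies
\begin{equation}\label{cover}
\sum_{z\in N_I,\ y(z)\in B}\omega(z)\ge\frac14 .
\end{equation}

Suppose not. For each $z$ in this sum, delete the closed interval $[u(z)-\omega(z),u(z)+\omega(z)]$ from $(0,1)$. The remaining set $U$ has length greater than $1/2$, so $A=U\times B$ has measure at least $\eps$ in the original coordinates. Thus some $z\in N$ equals $\E\hat X$, where $X$ takes finitely many values in $A$.

This $z$ occurs in the sum, because $z'\in(0,1)\times B$. By \eqref{variance}, its rescaled height lies in $[0,n]$, and therefore equals $\omega(z)^2$. But every point of $A$ is at distance greater than $\omega(z)$ from $z'$. This contradicts \eqref{variance} and proves \eqref{cover}.

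Applying \eqref{cover} to $\lfloor1/\delta\rfloor$ disjoint slabs shows that $N_I$ has total weight at least $1/(8\delta)$. Summing over the $r^{-n}$ cubes gives
\[
\sum_{z\in N}\omega_r(z)\ge\frac1{16\eps}.
\]
Now sum over $r$ and use \eqref{sums}. We obtain $W(\eps)\ge cL/\eps$, and Lemma~\ref{scaling} completes the proof of Theorem~\ref{thm2}.

For Theorem~\ref{thm3} we round the weights at random. For $z\in N_I$, select $y(z)$ independently with probability $\min\{1,C_3L\,\omega(z)\}$, and let $S_I$ be the sum of these probabilities. By \eqref{cover}, a given convex subset of $(0,1)^m$ of volume at least $\delta$ is missed with probability at most $e^{-C_3L/4}$.

By Lemma~\ref{box}, every convex subset of $(0,1)^m$ of volume at least $C\delta$ contains a parallelepiped of volume at least $\delta$ from a fixed family of size at most $e^{CL}$. For large $C_3$, all such convex sets are therefore met with probability greater than $1/2$. By Markov's inequality, at most $2S_I$ points are selected with probability at least $1/2$. Hence
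\[
D_m(C\delta)\le2S_I .
\]
Summing over $I$ and using \eqref{mono}, we find
\[
\sum_{z\in N}\min\{1,C_3L\,\omega_r(z)\}\ge\frac c\eps\,\rho_m(C\eps^{2/3}).
\]
Summing over $r$ and using \eqref{sums} gives
\[
W(\eps)\ge\frac{cL}{\eps\log L}\,\rho_m(C\eps^{2/3}).
\]
Since $C\eps^{2/3}\le\eps^{1/2}$ for small $\eps$, Lemma~\ref{scaling} completes the proof of Theorem~\ref{thm3}. \qed

\end{document}
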